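\documentclass[a4paper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
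\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fib}{fib}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Moduli spaces for arbitrary Bridgeland stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a semistable reduction theorem over bases of any dimension for every numerical Bridgeland stability condition on a smooth and proper dg-category. No boundedness or generic flatness is assumed. It follows that, in the absence of strictly semistable objects, the stable objects of a given class have a separated moduli space whose irreducible components are proper. In characteristic $0$ we also give necessary and sufficient conditions for the semistable objects to admit a good moduli space, and show that its irreducible components are then proper. As an application we show that smooth components of moduli spaces of the first kind are projective over $\bC$.
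\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most uses of Bridgeland stability conditions \cite{Bri} in algebraic geometry rest on moduli spaces of semistable objects. The definition of a stability condition, however, does not mention families. One would like to know whether it nevertheless forces the stack $\cM_\sigma(v,\phi)$ of $\sigma$-semistable objects of class $v$ and phase $\phi$ to be algebraic and to have a proper moduli space. This question goes back to Abramovich and Polishchuk \cite{AP} and is recorded as open in \cite[\S 1.1]{LLL}.

Alper, Halpern-Leistner and Heinloth \cite[Thm.~7.27, Ex.~7.29]{AHLH} constructed proper good moduli spaces in characteristic $0$ under two main hypotheses: generic flatness of the heart and boundedness of semistable objects. These have been checked for particular stability conditions, for instance in \cite{Toda,PT,BLM}. Halpern-Leistner and Robotis \cite{HLR} showed that it suffices to bound $\dim\Hom(G,E)$, for each fixed $G$, by a multiple of the mass of $E$, and conjectured that such a bound always exists. It does exist on a distinguished component of the stability manifold of any projective variety \cite{LLL}.

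Z.~Li \cite{Li} has recently disproved this conjecture on Mumford's ruled surface. In his example the stable objects of a fixed class $v$ are unbounded, so they cannot have a proper moduli space. Our main result says that, when there are no strictly semistable objects, the only thing that can go wrong is that there are infinitely many components.

Throughout, $\cC$ is a smooth and proper dg-category over an algebraically closed field $k$, for example the derived category of a smooth projective variety or a semiorthogonal component of one. Stability conditions are numerical and satisfy the support property with respect to some lattice $\Lambda$, which need not be the full numerical Grothendieck group.

\begin{thmx}\label{T:A}
Let $\sigma$ be any stability condition on $\cC$, let $0\neq v\in\Lambda$ and let $\phi\in\bR$. Suppose that every semistable object of class $v$ and phase $\phi$ is stable. Then $\cM_\sigma(v,\phi)$ is a $\bG_m$-gerbe over a separated algebraic space $M_\sigma(v,\phi)$, locally of finite type over $k$, and every irreducible component of $M_\sigma(v,\phi)$ is proper.
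\end{thmx}

The characteristic of $k$ is arbitrary here, and the hypothesis holds whenever $v$ is primitive and $\sigma$ is generic. It also holds for the objects $L^{\otimes n}[1]$ of \cite[Thm.~1.1]{Li}. They have the same class in $\Lambda$ but lie on distinct connected components, so the passage to components is necessary. The statement is analogous to Fujiki's compactness theorem for irreducible components of Douady spaces \cite{Fujiki}.

Valuative criteria for DVRs cannot prove Theorem~\ref{T:A}, because they do not detect quasi-compactness. We deduce it from our second result, a version of Langton's theorem \cite{Langton} in which the DVR is replaced by a variety of any dimension. Strictly semistable objects are allowed.

\begin{thmx}\label{T:B}
Let $\sigma$ be any stability condition on $\cC$. Let $T$ be a variety and $U\subset T$ a dense open subset. For every morphism $U\to\cM_\sigma(v,\phi)$ there is a finite sequence of blow-ups $T'\to T$, with centers disjoint from $U$, such that the morphism extends to $T'\to\cM_\sigma(v,\phi)$.
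\end{thmx}

Let us describe the proof informally. We extend the family to $T$ without regard to stability. The locus where it is most unstable carries a natural closed subscheme structure. We blow up this subscheme and make an elementary modification along the exceptional divisor. Because we used the scheme structure, \emph{every} fiber over that divisor strictly improves. Masses do not increase, so by the support property only finitely many improvements are possible. Taking $T$ projective then exhibits a component of the moduli space as the image of a projective variety.

For one-dimensional bases, versions of Langton's theorem in this context appear in \cite[\S 4]{AP}, \cite[Thm.~16.1]{BLM} and, for $\Theta$-strata, in \cite[Thm.~B]{AHLH}. Modifications along exceptional divisors are a familiar tool in wall-crossing for sheaves; see for example \cite{Yamada}. The form of Theorem~\ref{T:B} is modeled on flattening by blow-ups \cite{RG}.

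In the presence of strictly semistable objects, we combine Theorem~\ref{T:B} with the existence theorem of \cite{AHLH}.

\begin{thmx}\label{T:C}
Let $k$ be uncountable of characteristic $0$, let $\sigma$ be any stability condition on $\cC$, and fix $\phi\in\bR$. The stacks $\cM_\sigma(v,\phi)$, $0\neq v\in\Lambda$, all admit good moduli spaces if and only if the stable objects form an open substack of each of them.

In this case the good moduli spaces are separated and locally of finite type, their $k$-points are the \textsf{S}-equivalence classes, and their irreducible components are proper.
\end{thmx}

Theorem~\ref{T:gms} gives a criterion for a single class $v$ that does not need $k$ to be uncountable. We verify it when the Jordan--H\"older factors of each object have pairwise non-proportional classes (Proposition~\ref{P:multfree}). Two questions are not settled here. We do not know whether stability, as opposed to semistability, is always an open condition. We also do not know whether a connected component can have infinitely many irreducible components.

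\subsubsection*{Applications}
Once a component is known to be proper, the positivity argument of Bayer and Macr\`i \cite{BM} can be combined with a projectivity criterion of Villalobos-Paz \cite{VP}. Over $\bC$ we find that, in the situation of Theorem~\ref{T:A}, every smooth component is a projective variety (Corollary~\ref{C:projective}). Recent projectivity theorems such as \cite{Proj} allow singular moduli spaces, but concern stability conditions for which boundedness is known.

\section{Preliminaries}

A variety is an integral separated scheme of finite type over $k$, and points are $k$-points unless stated otherwise. All functors are derived. We take $\cC$ to be pretriangulated and idempotent complete, so that $\cC=\Perf(A)$ for a smooth and proper dg-algebra $A$. We write $G\in\cC$ for the generator $A$.

\subsection{Reminder on families of objects}\label{S:families}

For a separated noetherian $k$-scheme $T$, let $\cD_T$ be the derived $\infty$-category of $A\otimes\cO_T$-modules with quasi-coherent cohomology, and let $\cC_T\subset\cD_T$ be the subcategory of perfect modules. We write $E_{T'}$ for the pullback of $E$ along $T'\to T$, and $\cD_R$, $\cC_R$ when $T=\Spec R$. We use the following standard facts.

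\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} An object of $\cD_T$ lies in $\cC_T$ if and only if its underlying complex of $\cO_T$-modules is perfect \cite[Lem.~2.8]{TV}. Hence perfect modules are preserved by proper pushforwards of finite Tor-dimension, and if $E\in\cC_T$ has $E_t=0$, then $E$ vanishes near $t$.
\item\label{F2} For $E,F\in\cC_T$ the complex $\RHom_T(E,F)$ on $T$ is perfect and commutes with base change. If its fibers lie in degrees $\geq0$, it is locally a complex of vector bundles $V^0\to V^1\to\cdots$. The spaces of maps $E_{T'}\to F_{T'}$ are then discrete, and are represented by the affine $T$-scheme of finite type given locally by $\ker(V^0\to V^1)$.
\item\label{F3} Dualizing modules identifies $(\cC_T)^{\mathrm{op}}$ with $(\cC^{\mathrm{op}})_T$, compatibly with pullback.
\item\label{F4} If $U\subset T$ is open and $E\in\cC_U$, then $E\oplus E[1]$ extends to an object of $\cC_T$. This follows from the localization theorem of Thomason and Neeman \cite[Thm.~2.1]{Neeman}. It applies because the kernel of $\cD_T\to\cD_U$ is generated by the compact objects $G\otimes P$, with $P$ a perfect complex supported on $T\smallsetminus U$.
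\end{enumerate}

For $E\in\cC$ put $h(E)=\sum_i(1+|i|)\dim\Hom(G,E[i])$. A set of objects is \emph{bounded} if $h$ is bounded on it. The fibers of a family over a scheme of finite type form a bounded set. Shifts by $\pm1$, extensions and direct summands of objects from bounded sets again form bounded sets.

\begin{thm}[{\cite[Thm.~3.6, Prop.~3.20, Cor.~3.21]{TV}}]\label{T:TV}
Families of objects of $\cC$ with no negative self-extensions form an algebraic stack $\cM_\cC$, locally of finite type over $k$. For each $n$, the locus $h\leq n$ is a quasi-compact open substack.
\end{thm}

\begin{rem}\label{R:curves}
A separated morphism $Y\to T$ of schemes of finite type over $k$ is proper provided that, for every pointed smooth curve $(B,b)$ mapping to $T$, every lift $B\smallsetminus b\to Y$ extends over $b$. To see this, embed $Y$ as a dense open subscheme of a proper $T$-scheme and consider a curve through a boundary point that meets $Y$.
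\end{rem}

\subsection{Reminder on stability conditions}

Fix a lattice $\Lambda$ of finite rank, a norm on $\Lambda_\bR$, and a homomorphism $\cl\colon K_0(\cC)\to\Lambda$ that vanishes on the kernel of the Euler form. The class $\cl(E_t)$ is then locally constant in families. A \emph{stability condition} $\sigma=(Z,\cP)$ consists of a central charge $Z\colon\Lambda\to\bC$ and a compatible slicing $\cP$ \cite{Bri}, such that for some constant $C$ we have $\|\cl(E)\|\leq C|Z(E)|$ for all semistable $E$. This last condition is the \emph{support property}.

For an interval $I$, we write $\cP(I)$ for the objects whose Harder--Narasimhan (HN) factors have phases in $I$. Each $\cP(\phi)$ is an abelian category of finite length. Two of its objects are \emph{\textsf{S}-equivalent} if they have the same Jordan--H\"older factors, counted with multiplicity. For $T$ of finite type, $\cM_\sigma(v,\phi)(T)$ is the groupoid of $E\in\cC_T$ with $E_t\in\cP(\phi)$ and $\cl(E_t)=v$ for all $t\in T(k)$. We always assume $v\neq0$.

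The \emph{mass} $m(E)$ is the sum of $|Z(E_i)|$ over the HN factors $E_i$ of $E$. By \cite[Prop.~3.3]{Ikeda}, every exact triangle $E'\to E\to E''$ satisfies
\begin{equation}\label{E:mass}
m(E)\leq m(E')+m(E'').
\end{equation}

\begin{lem}\label{L:finite}
Semistable objects of bounded mass, with phases in a bounded interval, have finitely many classes and phases. If $T$ is of finite type and $E\in\cC_T$, then $m(E_t)$ is bounded and the HN factors of the $E_t$ have finitely many classes and phases.
\end{lem}

\begin{proof}
The first claim follows from the support property. For the second we may take $T$ affine. Then $E$ is a summand of a finite iterated extension of shifts of $G\otimes\cO_T$. This bounds the phases of $E_t$, and by \eqref{E:mass} it bounds the mass.
\end{proof}

We call $\sigma$ \emph{rational} if $Z(\Lambda)\subset\bQ(i)$, and we call $\theta\in\bR$ a \emph{rational direction} if $e^{i\pi\theta}\in\bR_{>0}\cdot\bQ(i)$. If $\sigma$ is rational, then $\cP(0,1]$ is noetherian \cite[\S 5]{AP}. Multiplying $Z$ by an element of $\bQ(i)$, we see that the same holds for $\cP(\theta-1,\theta]$ whenever $\theta$ is a rational direction. The opposite stability condition $\sigma^{\mathrm{op}}$ on $\cC^{\mathrm{op}}$, with central charge $\overline Z$ and slicing $\cP^{\mathrm{op}}(\theta)=\cP(-\theta)$, is then rational as well.

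The following reduction to the rational case is standard; compare \cite[Ex.~7.29]{AHLH}.

\begin{lem}\label{L:rational}
Given $\sigma$, $v$ and $\phi$ with $Z(v)\in\bR_{>0}e^{i\pi\phi}$, there is a rational stability condition $\sigma'$ such that $\cM_\sigma(v,\phi)=\cM_{\sigma'}(v,1)$ and the objects of this stack have the same Jordan--H\"older filtrations for $\sigma$ and $\sigma'$.
\end{lem}

\begin{proof}
Rotate $\sigma$ so that $\phi=1$. By the deformation theorem \cite[Thm.~7.1]{Bri}, \cite[Thm.~1.2]{Bayer}, every $Z'$ close to $Z$ is the central charge of a stability condition $\sigma'$ whose slicing has distance less than $1/8$ from $\cP$. After enlarging $C$, it is a support constant for all of these. Put $N=2|Z(v)|$, and let $\Gamma\subset\Lambda$ be the finite set consisting of $v$ and all $w$ with $\|w\|\leq4CN$. Choose $Z'$ rational such that, for all $w\in\Gamma$, we have $|Z'(w)-Z(w)|\leq|Z(v)|$ and the numbers $\Im Z'(w)$ and $\Im Z(w)$ have the same sign in $\{-,0,+\}$. This is possible because the vanishing conditions are linear equations with rational coefficients.

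Let $\tau,\tau'$ be $\sigma,\sigma'$ in either order, and let $E\in\cP_\tau(1)$ satisfy $|Z_\tau(E)|\leq N$. It suffices to show that $E\in\cP_{\tau'}(1)$. The $\tau'$-phases of $E$ lie in $(7/8,9/8)$ and $|Z_{\tau'}(E)|\leq2N$, so the $\tau'$-mass of $E$ is at most $4N$. Let $E_1\to E\to E_2$ be the triangle with $E_1\in\cP_{\tau'}(>1)$ and $E_2\in\cP_{\tau'}(\leq1)$. Then $\cl(E_1)\in\Gamma$, and $E_1,E_2\in\cP_\tau(3/4,5/4)$. The triangle $E_2[-1]\to E_1\to E$ shows that $E_1\in\cP_\tau(3/4,1]$, so $\Im Z_\tau(E_1)\geq0$. If $E_1$ were nonzero we would have $\Im Z_{\tau'}(E_1)<0$, so $E_1=0$. Since $\Im Z_{\tau'}(E)=0$, it follows that $E\in\cP_{\tau'}(1)$.
\end{proof}

\subsection{Reminder on constant families of \texorpdfstring{$t$}{t}-structures}\label{S:hearts}

We recall the construction of \cite{AP} in the form given in \cite[\S 6.1]{HL}; see also \cite[\S 2]{HLR}. Let $\cA\subset\cC$ be the heart of a bounded $t$-structure, and assume that $\cA$ is noetherian. The $t$-structure extends to $\cD_k=\Ind(\cC)$, compatibly with filtered colimits, with heart $\hA=\Ind(\cA)$ \cite[Prop.~2.13]{AGH}. For a $k$-algebra $R$, the category $\cD_R$ consists of $R$-modules in $\cD_k$. As $R\otimes_k(-)$ is $t$-exact, $\cD_R$ has a $t$-structure for which the forgetful functor is $t$-exact. Its heart is the category $\hA_R$ of $R$-module objects in $\hA$. We write $H^i$ for its cohomology functors.

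If $R$ is essentially of finite type, then $\hA_R$ is locally noetherian \cite[Cor.~B6.3]{AZ}, with noetherian generators $R\otimes_kF$ for $F\in\cA$. For an $R$-module $N$ the functor $N\otimes_R(-)$ is right $t$-exact, and it is $t$-exact if $N$ is flat. In particular, if $E\in\cD_R^{\leq0}$ and $I\subset R$ is an ideal, then
\[
H^0(E_{R/I})=H^0(E)/IH^0(E).
\]
We call $M\in\cD_R$ \emph{flat} if $N\otimes_RM\in\hA_R$ for every $R$-module $N$. Equivalently, $M$ is a flat object of $\hA_R$ in the sense of \cite[Def.~7.2]{AHLH}.

\begin{lem}\label{L:hearts}
Let $R$ be essentially of finite type over $k$.
\begin{enumerate}
\item If $E\in\cC_R$, then the $H^i(E)$ are noetherian, and only finitely many are nonzero.
\item A noetherian object $M\in\hA_R$ lies in $\cC_R$ if $R$ is regular or if $M$ is flat. In particular, truncation preserves $\cC_R$ when $R$ is regular.
\item An object $E\in\cC_R$ is flat if and only if $E_{k(\mathfrak p)}\in\hA_{k(\mathfrak p)}$ for every prime $\mathfrak p\subset R$.
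\end{enumerate}
\end{lem}

\begin{proof}
(1) The bounded objects with noetherian cohomology form a thick subcategory that contains $R\otimes_kG$.

(2) Let $S$ be the Serre functor of $\cC$, and choose $c$ such that $G$ and $SG$ have cohomology in degrees $[-c,c]$. Then $\Ext^i(G,F)=0$ for $|i|>c$ and $F\in\cA$, and hence also for $F\in\hA$. Every noetherian $M$ fits into an exact sequence $0\to M'\to R\otimes_kF\to M\to0$ with $F\in\cA$ and $M'$ noetherian. By descending induction on $i$, the $R$-module $\Ext^i_{\cD_k}(G,M)$ is finitely generated for all noetherian $M$. So the complex of $R$-modules underlying $M$ has bounded coherent cohomology. It is perfect if $R$ is regular. If $M$ is flat, it has Tor-amplitude in $[-c,c]$ and is again perfect. Now apply \ref{F1}.

(3) The condition is clearly necessary. For the converse, it suffices to show that $E_{R/\mathfrak p}$ lies in the heart for every prime $\mathfrak p$, since the heart is closed under extensions and filtered colimits. Suppose that $\mathfrak p$ is maximal among the primes where this fails. For $f\notin\mathfrak p$, the cone $E_{R/(\mathfrak p,f)}$ of multiplication by $f$ on $E_{R/\mathfrak p}$ lies in the heart. So $f$ is injective on $H^i(E_{R/\mathfrak p})$ for $i<0$ and surjective for $i>0$. For $i\neq0$ this object is noetherian and vanishes over $k(\mathfrak p)$, so it is killed by some $f\notin\mathfrak p$. It is therefore zero, a contradiction.
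\end{proof}

\begin{lem}\label{L:curve}
Let $B$ be a smooth affine curve, let $\pi$ generate the ideal of a point $b\in B$, and let $E\in\cC_B$. If $H^i(E_b)=0$, then $H^i(E)$ vanishes near $b$ and $\pi$ is injective on $H^{i+1}(E)$.
\end{lem}

\begin{proof}
The triangle $E\xrightarrow{\pi}E\to E_b$ shows that $\pi$ is injective on $H^{i+1}(E)$ and surjective on $H^i(E)$. A surjective endomorphism of a noetherian object is invertible. So $H^i(E)\in\cC_B$ has zero fiber at $b$, and \ref{F1} applies.
\end{proof}

\section{Harder--Narasimhan filtrations in families}

In this section we show that HN filtrations exist generically in families and that semistability is an open condition. Both facts are needed as input to Theorem~\ref{T:B}. We include proofs because we know of no published reference without additional hypotheses.

The starting point is the argument of \cite[\S 3.5]{AP}, which finds a dense set of flat fibers. Call a subset of $k^d$ \emph{large} if either $d=0$ and it is nonempty, or $d>0$ and its slice over $a_1$ is large in $k^{d-1}$ for all but finitely many $a_1\in k$. Large sets are nonempty and closed under finite intersections, and nonempty Zariski open sets are large.

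Let $T=\Spec R$ be a variety with a fixed \'etale map $x\colon T\to\bA^d$. A property holds for \emph{almost all} $t\in T(k)$ if it holds on the preimage of a large set. Finitely many such properties hold simultaneously at some point. For a curve, ``almost all'' means ``all but finitely many''.

\begin{lem}\label{L:almost}
In the setting of \S\ref{S:hearts}, if $M\in\hA_R$ is noetherian, then $M_t\in\cA$ for almost all $t$.
\end{lem}

\begin{proof}
The sum of the subobjects $\ker(x_1-a_1)\subset M$, for $a_1\in k$, is direct. So all but finitely many of them vanish. For such $a_1$, the cone of $x_1-a_1$ is the noetherian object $M/(x_1-a_1)M$, and we repeat the argument with $x_2,\dots,x_d$. For $a$ in a large set we find that the Koszul complex of $x-a$ on $M$ lies in the heart. This complex is $\bigoplus_{x(t)=a}M_t$.
\end{proof}

To pass from almost all points to an open set, we use the lemma for both $\sigma$ and $\sigma^{\mathrm{op}}$.

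\begin{prop}\label{P:generic}
Let $\sigma$ be rational, let $T$ be a variety, and let $E\in\cC_T$ and $\theta\in\bR$. There are a dense open subset $U\subset T$ and a triangle $E'\to E_U\to E''$ in $\cC_U$ such that $E'_t\in\cP(>\theta)$ and $E''_t\in\cP(\leq\theta)$ for all $t\in U(k)$.
\end{prop}

\begin{proof}
We may assume that $T$ is affine and \'etale over $\bA^d$. By Lemma~\ref{L:finite} we may increase $\theta$ slightly, so that it is a rational direction and is not the phase of an HN factor of any $E_t$.

Truncate $E$ using the noetherian heart $\cP(\theta,\theta+1]$. By Lemma~\ref{L:hearts} this gives a triangle $E'\to E\to E''$ in $\cC_T$ with $E'\in\cD_T^{\leq0}$ and $E''\in\cD_T^{\geq1}$. Right exactness gives $E'_t\in\cP(>\theta)$ for all $t$. Lemma~\ref{L:almost}, applied to the $H^i(E'')$, gives $E''_t\in\cP(\leq\theta)$ for almost all $t$. At these points $E''_t$ is an HN truncation of $E_t$, so in fact $E''_t\in\cP(<\theta)$.

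Now apply the same construction to $E''$ and $\sigma^{\mathrm{op}}$, using \ref{F3}. We obtain a triangle $F'\to E''\to F''$ with $F''_t\in\cP(<\theta)$ for all $t$, and $F'_t\in\cP(\geq\theta)$ for almost all $t$. Choose $t$ with both $E''_t\in\cP(<\theta)$ and $F'_t\in\cP(\geq\theta)$. Uniqueness of HN filtrations gives $F'_t=0$. So $F'$ vanishes on a neighborhood $U$ of $t$, and there $E''\cong F''$.
\end{proof}

\begin{cor}\label{C:open}
If $\sigma$ is rational, $T$ is of finite type and $E\in\cC_T$, then for every interval $I$ the set $\{t\in T(k)\mid E_t\in\cP(I)\}$ is open. For arbitrary $\sigma$, the stack $\cM_\sigma(v,\phi)$ is an open substack of $\cM_\cC$ and has affine diagonal.
\end{cor}

\begin{proof}
By Lemma~\ref{L:finite} and duality, it suffices to treat $I=(\theta,\infty)$ for a rational direction $\theta$. The set is constructible by Proposition~\ref{P:generic} and noetherian induction. If it were not open, there would be a pointed smooth curve $(B,b)\to T$ with only $b$ mapping into it. Lemma~\ref{L:curve}, for the heart $\cP(\theta,\theta+1]$, shows that $E_B\in\cD_B^{\leq0}$ after shrinking $B$ around $b$. Then all of $B$ maps into the set, a contradiction.

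The second claim follows from the first and Lemma~\ref{L:rational}. The diagonal is affine by \ref{F2}, since the isomorphisms between $E$ and $F$ form a closed subscheme of $\underline{\Hom}(E,F)\times\underline{\Hom}(F,E)$.
\end{proof}

\section{Semistable reduction over an arbitrary variety}

In this section we prove Theorem~\ref{T:B}. We first put a scheme structure on the most unstable locus of a family, and then show that one modification along its blow-up removes it.

Assume that $\sigma$ is rational. Let $T$ be a variety and $0\neq E\in\cC_T$. By Lemma~\ref{L:finite} there is a smallest phase $\psi$ among the HN factors of the fibers of $E$. For every $t$ we have a triangle
\[
F_t\to E_t\to Q_t,\qquad F_t\in\cP(>\psi),\quad Q_t\in\cP(\psi),
\]
where $Q_t$ may be zero. Let $\mu>0$ be the maximum of $m(Q_t)$. We call $(\psi,\mu)$ the \emph{type} of $E$.

We will work with the noetherian heart $\cA=\cP(\psi-1,\psi]$. For this $t$-structure $\cP(>\psi)=\cC^{\leq-1}$, so $E_t\in\cC^{\leq0}$ and $H^0(E_t)=Q_t$. The subcategory $\cP(\psi)\subset\hA$ is closed under subobjects, quotients and extensions, and the mass is additive on it.

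\subsection{The most unstable stratum}

Let $\cN$ be the disjoint union of the stacks $\cM_\sigma(w,\psi)$ with $|Z(w)|=\mu$. By \ref{F2}, the maps from $E$ to the universal object over $\cN$ form an algebraic stack, affine and of finite type over $T\times\cN$. Let $W$ be the open substack where $\fib(E\to Q)$ has fibers in $\cP(>\psi)$; see Corollary~\ref{C:open}.

\begin{prop}\label{P:stratum}
The morphism $W\to T$ is a closed immersion, and $W(k)=\{t\mid m(Q_t)=\mu\}$.
\end{prop}

\begin{proof}
Let $E_S\to Q_1$ and $E_S\to Q_2$ be two points of $W$ over an affine $T$-scheme $S$ of finite type, and put $F_1=\fib(E_S\to Q_1)$. The perfect complex $\RHom_S(F_1,Q_2)$ has fibers in degrees $\geq1$, so the space of maps $F_1\to Q_2$ is contractible. Hence there is a unique map $Q_1\to Q_2$ under $E_S$, and by symmetry it is an isomorphism. Thus $W\to T$ is a monomorphism, locally of finite type, and in particular $W$ is a scheme. The description of $W(k)$ is clear.

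By Proposition~\ref{P:generic} and noetherian induction, $W(k)$ is covered by finitely many locally closed subvarieties of $T$ that lift to $W$. So $W$ is of finite type, and it remains to check the condition of Remark~\ref{R:curves}.

Let $(B,b)\to T$ be a pointed smooth curve such that $B\smallsetminus b$ lifts to $W$. After shrinking $B$ around $b$, we may assume that $B$ is affine, that $b$ is cut out by a function $\pi$, and that $E_B\in\cD_B^{\leq0}$ (Lemma~\ref{L:curve}). Let $\overline M\in\cC_B$ be the quotient of $H^0(E_B)$ by its $\pi$-power torsion. By Lemma~\ref{L:almost}, we have $\overline M_{b'}=Q_{b'}$ for all but finitely many $b'$. So all fibers of $\overline M$ satisfy $|Z|=\mu$. The fiber $\overline M_b=\overline M/\pi\overline M$ is a quotient of $Q_b$, and $m(Q_b)\leq\mu$. It follows that $\overline M_b=Q_b$. Hence $E_B\to\overline M$ defines a lift to $W$ near $b$. It agrees with the given lift because $W\to T$ is a monomorphism.
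\end{proof}

\subsection{Elementary modification along the exceptional divisor}

Suppose that $W\neq T$. Let $p\colon T'\to T$ be the blow-up of the closed subscheme $W$, and let $i\colon D\to T'$ be the exceptional Cartier divisor. The universal map on $W$ pulls back to a map $E_D\to Q_D$. We define
\[
E'=\fib\bigl(p^*E\to i_*Q_D\bigr),
\]
which lies in $\cC_{T'}$ by \ref{F1} and agrees with $E$ away from $D$.

\begin{prop}\label{P:step}
For all $t\in T'(k)$ we have $m(E'_t)\leq m(E_{p(t)})$. The type $(\psi',\mu')$ of $E'$ satisfies either $\psi'>\psi$, or $\psi'=\psi$ and $\mu'<\mu$.
\end{prop}

\begin{proof}
Besides the mass inequality, we must show that $E'_t\in\cP(\geq\psi)$ and $m(H^0(E'_t))<\mu$ for all $t$. All three claims are clear for $t\notin D$. For $t\in D$, choose a pointed smooth curve $(B,b)\to(T',t)$ whose image is not contained in $D$. Let $R=\cO_{B,b}$, with uniformizer $\pi$, and put $R_j=R/\pi^j$. The preimage of $W$ in $\Spec R$ is the preimage of $D$, so it equals $\Spec R_n$ for some $n\geq1$. Let $Q_n\in\cC_{R_n}$ be the pullback of $Q_D$. As $\Spec R$ and $D$ are Tor-independent over $T'$, we have
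\[
E'_R=\fib(E_R\to Q_n).
\]

The triangle of $R_n$-modules $k[1]\to R_n\otimes_Rk\to k$ gives a triangle $Q_b[1]\to Q_n\otimes_Rk\to Q_b$. Applying the octahedral axiom to $E_b\to Q_n\otimes_Rk\to Q_b$, we obtain a triangle
\[
Q_b\to E'_t\to F_b.
\]
Hence $E'_t\in\cP(\geq\psi)$, and \eqref{E:mass} gives $m(E'_t)\leq m(Q_b)+m(F_b)=m(E_b)$.

By Lemma~\ref{L:curve} we have $E_R\in\cD_R^{\leq0}$. Put $M=H^0(E_R)$. As objects of $\cD_k$, the module $Q_n$ is an iterated extension of copies of $Q_b$, and $\fib(E_{R_n}\to Q_n)$ is an iterated extension of copies of $F_b\in\cC^{\leq-1}$. Therefore $Q_n=H^0(E_{R_n})=M/\pi^nM$. It follows that $E'_R\in\cD_R^{\leq0}$ and $H^0(E'_R)=\pi^nM$. So $H^0(E'_t)$ is the last term in the chain of surjections
\begin{equation}\label{E:chain}
Q_b=M/\pi M\xrightarrow{\ \pi\ }\pi M/\pi^2M\xrightarrow{\ \pi\ }\cdots\xrightarrow{\ \pi\ }\pi^nM/\pi^{n+1}M.
\end{equation}

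Suppose that this last term has mass $\mu$. Then all maps in \eqref{E:chain} are isomorphisms. Consequently $N=M/\pi^{n+1}M$ satisfies $\ker(\pi|_N)=\pi^nN$ and $\ker(\pi^n|_N)=\pi N$. The periodic resolution
\[
\cdots\xrightarrow{\ \pi\ }R_{n+1}\xrightarrow{\ \pi^n\ }R_{n+1}\xrightarrow{\ \pi\ }R_{n+1}
\]
of $k$ now shows that $k\otimes_{R_{n+1}}N=Q_b$. Every $R_{n+1}$-module is a finite extension of $k$-vector spaces, so $N$ is flat over $R_{n+1}$. By Lemma~\ref{L:hearts} it lies in $\cC_{R_{n+1}}$. The map $E_{R_{n+1}}\to H^0(E_{R_{n+1}})=N$ has closed fiber $E_b\to Q_b$, so it is an $R_{n+1}$-point of $W$. This is impossible, since the preimage of $W$ in $\Spec R$ is $\Spec R_n$.
\end{proof}

\subsection{Proof of the semistable reduction theorem}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By Lemma~\ref{L:rational} we may assume that $\sigma$ is rational and $\phi=1$. Let $E^\circ\in\cC_U$ be the given family. Using \ref{F4}, extend $E^\circ\oplus E^\circ[1]$ to an object $E\in\cC_T$. As long as the stratum $W$ is disjoint from $U$, replace $(T,E)$ by the pair $(T',E')$ constructed above. This changes nothing over $U$.

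By Proposition~\ref{P:step}, the masses of the fibers remain below their initial bound and $\psi$ never decreases. We always have $\psi\leq1$, because of the fibers over $U$. So by Lemma~\ref{L:finite} only finitely many types can occur. Each step increases $(\psi,-\mu)$ lexicographically, and therefore the process stops.

At that point $W$ meets $U$, so the type is $(1,|Z(v)|)$. The projection $E^\circ\oplus E^\circ[1]\to E^\circ$ is then a lift of $U$ to $W$. As $W$ is a closed subscheme of a variety in which $U$ is dense, it is the whole variety. The morphism $W\to\cN$ is the required extension of $E^\circ$.
\end{proof}

\section{Construction of moduli spaces}

In this section we deduce Theorems~\ref{T:A} and~\ref{T:C}. We abbreviate $\cM=\cM_\sigma(v,\phi)$ and assume that it is nonempty. In statements about a single class $v$, Lemma~\ref{L:rational} allows us to assume that $\sigma$ is rational and $\phi=1$. We then use the heart $\cA=\cP(0,1]$.

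\subsection{Compactness of irreducible components}

We begin with the usual uniqueness of limits; compare \cite[\S 4]{AP}.

\begin{lem}\label{L:unique}
Let $R=\cO_{B,b}$ for a pointed smooth curve $(B,b)$, and let $E,F\in\cM(R)$ be isomorphic over the fraction field of $R$. Then $E_b$ and $F_b$ are \textsf{S}-equivalent. If they are stable, then $E\cong F$.
\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer. The $R$-module $\Hom(E,F)$ is finitely generated, so there is a generic isomorphism $f\colon E\to F$ that is not divisible by $\pi$. Then $f_b\neq0$. If the fibers are stable, $f_b$ is an isomorphism, and hence so is $f$.

In general, Lemma~\ref{L:curve} shows that $E$ and $F$ are objects of $\hA_R$ without $\pi$-torsion. So $f$ is injective, and its cokernel $N$ is killed by a power of $\pi$. As $N$ is a finite extension of quotients of $F_b$, it lies in $\cP(1)$. The snake lemma gives an exact sequence
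\[
0\to\ker(\pi|_N)\to E_b\to F_b\to N/\pi N\to0
\]
in $\cP(1)$. The outer terms are the kernel and cokernel of an endomorphism of an object of finite length, so they have the same Jordan--H\"older factors.
\end{proof}

The following consequence of Theorem~\ref{T:B} holds for all $\sigma$ and $v$, in any characteristic. It applies in particular to every irreducible component $\cY$ of $\cM$.

\begin{cor}\label{C:compact}
Let $U\to\cM$ be a morphism from an affine variety, and let $\cY\subset\cM$ be the reduced closure of its image. Then $U\to\cY$ extends to a projective variety $T\supset U$, and every $k$-point of $\cY$ is \textsf{S}-equivalent to a point in the image of $T$.
\end{cor}

\begin{proof}
To obtain $T$, apply Theorem~\ref{T:B} to a projective closure of $U$. Let $y\in\cY(k)$, and choose a smooth morphism $V\to\cY$ from a scheme of finite type, together with a point $\tilde y\in V$ over $y$. The image of $V\times_\cY U\to V$ is constructible and dense. So there is a pointed smooth curve $(B,b)\to(V,\tilde y)$ whose generic point lifts to $V\times_\cY U$. As $T$ is projective, the resulting rational map from $B$ to $U$ extends to $B\to T$. We now have two generically isomorphic maps $B\to\cM$, and Lemma~\ref{L:unique} applies.
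\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
By Corollary~\ref{C:open}, $\cM$ is algebraic and locally of finite type, with affine diagonal. A stable object has endomorphism ring $k$. So for $E\in\cM(T)$ the cone of $\cO_T\to\RHom_T(E,E)$ has fibers in degrees $\geq1$, and the inertia of $\cM$ is $\bG_m$. Rigidification \cite[Thm.~5.1.5]{ACV} makes $\cM$ a $\bG_m$-gerbe over a quasi-separated algebraic space $M$, locally of finite type over $k$.

The diagonal of $M$ is a monomorphism of finite type. By Tsen's theorem, maps from smooth curves to $M$ lift to $\cM$. If two such maps agree generically, their lifts are generically isomorphic by Hilbert's Theorem~90, so the maps agree by Lemma~\ref{L:unique}. By Remark~\ref{R:curves} the diagonal is proper. Thus $M$ is separated.

Let $Y\subset M$ be an irreducible component. Corollary~\ref{C:compact}, applied to its preimage in $\cM$, gives a dominant morphism $T\to Y$ from a projective variety. As $Y$ is separated, this morphism is surjective. Hence $Y$ is quasi-compact and universally closed, and so it is proper.
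\end{proof}

\subsection{Good moduli spaces without quasi-compactness}

From now on $k$ has characteristic $0$. We say that a stack \emph{satisfies the valuative criteria} if it is $\Theta$-reductive and \textsf{S}-complete \cite[Defs.~3.10 and 3.38]{AHLH} with respect to DVRs essentially of finite type over $k$. We use the existence theorem in the following form.

\begin{thm}[{\cite[Prop.~3.47, Thm.~5.4]{AHLH}}]\label{T:AHLH}
An algebraic stack of finite type over $k$ with affine diagonal that satisfies the valuative criteria admits a separated good moduli space of finite type.
\end{thm}

The theorem fails for stacks that are only locally of finite type \cite[Rem.~5.5]{AHLH}. It is enough, however, to bound one component at a time.

\begin{prop}\label{P:components}
Let $\cX$ be an algebraic stack, locally of finite type over $k$ with affine diagonal, that satisfies the valuative criteria. If the irreducible components of $\cX$ are quasi-compact, then $\cX$ admits a separated good moduli space, locally of finite type over $k$.
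\end{prop}

\begin{proof}
Let $\cU\subset\cX$ be a quasi-compact open substack. Choose a quasi-compact closed substack $\cY\subset\cX$ that contains $\cU$, for instance the scheme-theoretic closure of $\cU$. By Theorem~\ref{T:AHLH} there is a separated good moduli space $q\colon\cY\to Y$. Put
\[
\cU^\circ=\cY\smallsetminus q^{-1}\bigl(q(\cY\smallsetminus\cU)\bigr).
\]
The map $q$ is closed and sends disjoint closed subsets to disjoint subsets \cite[Thm.~4.16]{Alper}. So $\cU^\circ$ is open in $\cU$, and its $k$-points are exactly those whose closure in $\cX$ lies in $\cU$. In particular $\cU^\circ$ does not depend on $\cY$, and the substacks $\cU^\circ$ cover $\cX$.

Each $\cU^\circ$ has an open subspace of $Y$ as its good moduli space. If $\cU_1\subset\cU_2$, we may use the same $\cY$ for both. Thus $\cU_1^\circ$ is the preimage of an open subspace of the good moduli space of $\cU_2^\circ$. The filtered union of these separated spaces is the required good moduli space.
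\end{proof}

\begin{lem}\label{L:criteria}
The stack $\cM$ satisfies the valuative criteria.
\end{lem}

\begin{proof}
Let $\cU\subset\cM_\cC$ be the open substack whose $k$-points are the objects of $\cA$ (Corollary~\ref{C:open}). As $\Im Z(v)=0$, every object of $\cA$ of class $v$ lies in $\cP(1)$. So $\cM$ is open and closed in $\cU$, and it suffices to treat $\cU$.

By \cite[Lems.~7.16 and 7.17]{AHLH}, the stack of flat and finitely presented families in the locally noetherian category $\hA$ satisfies the valuative criteria. The stacks that appear in these criteria have presentations by rings essentially of finite type. It is therefore enough to show that, for such a ring $R$, the groupoid $\cU(R)$ consists of the flat noetherian objects of $\hA_R$. By Lemma~\ref{L:hearts} this reduces to the following claim: for a finitely generated field $K/k$, an object $E\in\cC_K$ lies in $\cU(K)$ if and only if it lies in $\hA_K$.

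Spread $E$ out over an affine variety $T$ that is \'etale over $\bA^d$. By Lemma~\ref{L:almost}, we have $H^i(E)_t=H^i(E_t)$ for all $i$ and almost all $t$. Hence the $H^i(E)$ with $i\neq0$ vanish generically if and only if the open set $\{t\mid E_t\in\cA\}$ is nonempty. This proves the claim.
\end{proof}

\subsection{Good moduli spaces for semistable objects}

\begin{thm}\label{T:gms}
For any stability condition $\sigma$ and $\cM=\cM_\sigma(v,\phi)$, the following are equivalent:
\begin{enumerate}
\item $\cM$ admits a good moduli space;
\item the Jordan--H\"older factors of any bounded subset of $\cM(k)$ form a bounded set;
\item every irreducible component of $\cM$ is quasi-compact.
\end{enumerate}
In this case the good moduli space is separated and locally of finite type, its $k$-points are the \textsf{S}-equivalence classes, and its irreducible components are proper.
\end{thm}

\begin{proof}
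(1) $\Rightarrow$ (2). Let $q\colon\cM\to M$ be a good moduli space. Scaling the class of an extension in $\cP(\phi)$ gives a map $[\bA^1/\bG_m]\to\cM$ that degenerates it to the split extension. The composition with $q$ is constant \cite[Thm.~6.6]{Alper}. So $q$ identifies an object with the direct sum of its Jordan--H\"older factors. By Theorem~\ref{T:TV}, a bounded set maps into a quasi-compact open subspace $V\subset M$. The stack $q^{-1}(V)$ is quasi-compact and contains all these direct sums. They are therefore bounded, and so are their summands.

(2) $\Rightarrow$ (3). By Corollary~\ref{C:compact} and (2), the Jordan--H\"older factors of the $k$-points of an irreducible component form a bounded set. The number of factors of each point is bounded, by the support property. So the $k$-points of the component are bounded, and Theorem~\ref{T:TV} applies.

(3) $\Rightarrow$ (1). This follows from Proposition~\ref{P:components} and Lemma~\ref{L:criteria}, which also show that $M$ is separated and locally of finite type.

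We have seen that \textsf{S}-equivalent objects have the same image in $M$. Conversely, two $k$-points with the same image have a common $k$-point in their closures \cite[Thm.~4.16]{Alper}. Both are \textsf{S}-equivalent to it, by Corollary~\ref{C:compact} with $U=\Spec k$. Finally, each irreducible component of $M$ is the image of one of $\cM$. It is thus dominated by a projective variety, and is proper as in the proof of Theorem~\ref{T:A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Suppose that $q\colon\cM\to M$ is a good moduli space, and let $\cY\subset\cM$ be the closed locus where $\dim\End(E)\geq2$. An object fails to be stable exactly when it is \textsf{S}-equivalent to a point of $\cY$. So the stable objects are the $k$-points of the open substack $\cM\smallsetminus q^{-1}(q(\cY))$.

Conversely, suppose that stability is open for all classes of phase $\phi$. We check condition (2) of Theorem~\ref{T:gms} for all $v$, by induction on the mass. Let $E\in\cM(T)$ for a variety $T$. By noetherian induction, it suffices to bound the Jordan--H\"older factors of $E_t$ for $t$ in a dense open subset. If one fiber is stable, this is clear.

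Otherwise, consider the stack of maps $E_t\to Q$ such that $Q$ and $\fib(E_t\to Q)$ are nonzero objects of $\cP(\phi)$ and $h(Q)\leq n$. It is of finite type by \ref{F2}, Theorem~\ref{T:TV} and Corollary~\ref{C:open}. As $n$ varies, the images of these stacks cover $T(k)$. Since $k$ is uncountable, one of the images contains a dense open subset. There $E_t$ is an extension of objects of smaller mass from a bounded set, and the induction hypothesis applies. The remaining assertions are part of Theorem~\ref{T:gms}.
\end{proof}

The conditions of Theorem~\ref{T:gms} hold automatically when the factors can be separated by perturbing $\sigma$.

\begin{prop}\label{P:multfree}
Suppose that the Jordan--H\"older factors of each object of $\cM(k)$, listed with multiplicity, have pairwise non-proportional classes in $\Lambda$. Then $\cM$ admits a separated good moduli space whose irreducible components are proper.
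\end{prop}

\begin{proof}
Consider a bounded set of non-stable objects of class $w$, each a subquotient in $\cP(1)$ of an object of $\cM(k)$. We show that each member is an extension of two nonzero objects of $\cP(1)$ from a bounded set. Condition (2) of Theorem~\ref{T:gms} then follows by induction on the mass.

Let $\Gamma$ be as in the proof of Lemma~\ref{L:rational}. Choose a linear form $u\colon\Lambda\to\bQ$ that vanishes on $w$, but on no element of $\Gamma\smallsetminus\bQ w$. For small rational $\epsilon>0$, let $\sigma_\pm$ be the deformations of $\sigma$ with central charges $Z_\pm=Z\pm i\epsilon u$. For a member $E$ of our set and either sign, let $E_1\to E\to E_2$ be the triangle with $E_1\in\cP_\pm(>1)$ and $E_2\in\cP_\pm(\leq1)$. These truncations are bounded, by Proposition~\ref{P:generic} and noetherian induction.

As in Lemma~\ref{L:rational}, we have $\cl(E_1)\in\Gamma$, $E_1\in\cP(3/4,1]$ and $E_2\in\cP[1,5/4)$. Since $\Im Z_\pm(E_1)\leq0$ and $\epsilon$ is small, $\Im Z(E_1)=0$. So $E_1$ and $E_2$ lie in $\cP(1)$. We have $E_2\neq0$ because $\Im Z_\pm(E)=0$. It remains to see that $E_1\neq0$ for one of the two signs.

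If not, then $E\in\cP_\pm(1)$ for both signs. Every subobject $F\subset E$ in $\cP(1)$ then lies in $\cP_\pm(7/8,1]$, so $\pm u(F)\geq0$. Thus all subobjects of $E$ have class in $\bQ w$, and so do all of its Jordan--H\"older factors. As $E$ is not stable, this contradicts the hypothesis.
\end{proof}

\subsection{Application: Projectivity of smooth components}

\begin{cor}\label{C:projective}
Let $k=\bC$. In the situation of Theorem~\ref{T:A}, every irreducible component $Y$ of $M_\sigma(v,\phi)$ that is smooth, or more generally $\bQ$-factorial and klt, is a projective variety.
\end{cor}

\begin{proof}
The space $Y$ is proper by Theorem~\ref{T:A}. By \cite[Cor.~3.4]{VP}, a proper $\bQ$-factorial klt algebraic space is projective if it carries a line bundle of positive degree on every curve. We check that the construction of Bayer and Macr\`i \cite[\S\S 3--4]{BM} provides one in the present generality.

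The Euler form factors through the finite-dimensional space $HH_0(\cC)$ \cite{Shk}, so it has finite rank. As $\sigma$ is rational, there are $P\in\cC$ and $r>0$ with $\chi(P,-)=r\Im Z$. For the universal object $E$, the line bundle $\det\RHom_\cM(P,E)$ has $\bG_m$-weight $r\Im Z(v)=0$. It therefore descends to a line bundle $L$ on $M_\sigma(v,\phi)$.

Let $B\to Y$ be a nonconstant map from a smooth projective curve, and lift it to $E\in\cM(B)$. Choose a finite map $f\colon B\to\bP^1$ and put $V_n=R\Gamma(B,E\otimes f^*\cO(n))\in\cC$. By Riemann--Roch, $\deg L|_B=r\Im Z(V_n)$ for all $n$. Each nonzero section $s$ of $\cO(1)$ gives a triangle
\[
V_n\xrightarrow{\ s\ }V_{n+1}\to C_s,
\]
where $C_s\in\cP(1)$ is an iterated extension of the $E_b$ with $s(f(b))=0$, and has each of them as a quotient.

Thus $s\colon H^i(V_n)\to H^i(V_{n+1})$ is bijective for $i\neq0,1$ and surjective for $i=1$. Fix a basis $s_0,s_1$ of sections. As $\cA$ is noetherian, $s_0$ is bijective on $H^1$ for $n\gg0$. Then so is every $s$, since $s_0^{-1}s$ is a surjective endomorphism. For such $n$ and $i\neq0$, the element $s_0^{-1}s_1-\lambda$ of the finite-dimensional algebra $\End(H^i(V_n))$ is invertible for all $\lambda\in\bC$. This forces $H^i(V_n)=0$.

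So for $n\gg0$ the object $V_n$ lies in $\cA$ and has every $E_b$ as a quotient. In particular $\Im Z(V_n)\geq0$. If equality held, then $V_n\in\cP(1)$ would have finite length. There would then be only finitely many $E_b$ up to isomorphism, which is not the case. Hence $\deg L|_B>0$.
\end{proof}

\end{document}
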